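\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Mbold}{\mathbf{M}}
\newcommand{\Nbold}{\mathbf{N}}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Qcal}{\mathcal Q}
\newcommand{\Ucal}{\mathcal U}
\newcommand{\Vcal}{\mathcal V}
\newcommand{\CBbb}{\mathbb C}
\newcommand{\RBbb}{\mathbb R}
\newcommand{\ZBbb}{\mathbb Z}
\newcommand{\ov}{\overline}
\newcommand{\CS}{\mathsf{CS}}
\newcommand{\vs}{\mathsf{vs}}
\newcommand{\st}{\mathsf{s}}
\DeclareMathOperator{\tr}{tr}
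\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Simultaneous uniformization of vector bundles and the complex Chern--Simons metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bers' theorem uniformizes two Riemann surfaces of opposite orientations by a single quasi-Fuchsian group. Its counterpart for vector bundles, which complexifies the theorem of Narasimhan--Seshadri, has been known near the unitary representations. We prove a global version in every rank and every genus at least two. Given very stable bundles with trivial determinant on two marked compact Riemann surfaces of opposite orientations, there are infinitely many flat bundles inducing both. They form a discrete set, and each of them persists along any analytic deformation of the data.

The proof rests on an analogue of the Liouville action, which for conjugate surfaces is the logarithmic norm of the complex metric on the Chern--Simons bundle. We show that this action is asymptotic to the sum of the harmonic energies of the flat bundle on the two surfaces. As applications, we determine the analytic continuation of the Narasimhan--Seshadri correspondence over the very stable locus, bound the number of branches of given action, and prove that the sum of the complex metrics over all branches converges to a holomorphic section.
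\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The theorem of Narasimhan--Seshadri \cite{NS} is to vector bundles what Fuchsian uniformization is to Riemann surfaces. In both cases a holomorphic object is described by a representation into a real Lie group, and the description depends only real analytically on moduli. For Riemann surfaces, Bers \cite{Bers} found the complexification: any two surfaces $X$ and $\ov Y$ of opposite orientations come from one representation into $\mathsf{PSL}_2(\CBbb)$. This is the reason why the invariants of hyperbolic surfaces extend holomorphically to the product of two Teichm\"uller spaces.

Eriksson--Freixas i Montplet--Wentworth \cite{EFW} studied such extensions by means of complex Chern--Simons bundles. For Riemann surfaces, their \emph{complex metric} is defined for all pairs $(X,\ov Y)$, see \cite[Theorem F]{EFW}. For vector bundles it is defined on the complex character variety, see \cite[Theorem A]{EFW}. To regard the latter as a function of a pair of holomorphic bundles, one needs a theorem of Bers' type. The purpose of this article is to prove one, with the complex metric itself as the main tool.

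Let $\Sigma$ be a closed oriented surface of genus $g\geq 2$, let $X$ and $Y$ be complex structures compatible with the orientation, and fix $r\geq 2$. Denote by $\Mbold$ the manifold of conjugacy classes of irreducible representations $\pi_1(\Sigma)\to\mathsf{SL}_r(\CBbb)$. Denote by $\Nbold(X)$ the moduli space of stable bundles of rank $r$ and trivial determinant on $X$, of dimension $d=(r^2-1)(g-1)$. A point $\rho\in\Mbold$ induces holomorphic bundles $E_\rho$ on $X$ and $F_\rho$ on $\ov Y$. On the open set $\Qcal^{\st}\subset\Mbold$ where both are stable, we obtain a holomorphic map between manifolds of dimension $2d$:
\[
 \Phi\colon\Qcal^{\st}\longrightarrow \Nbold(X)\times\Nbold(\ov Y),\qquad \rho\longmapsto (E_\rho,F_\rho).
\]
A bundle is \emph{very stable} if it has no non-zero nilpotent Higgs field. By Laumon \cite{Laumon}, such bundles form a dense Zariski open subset $\Nbold^{\vs}(X)\subset\Nbold(X)$. We put
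\[
 \Ucal=\Nbold^{\vs}(X)\times\Nbold^{\vs}(\ov Y),\qquad \Qcal=\Phi^{-1}(\Ucal).
\]
Finally, let $e_X(\rho)$ be the energy of the harmonic metric of $\rho$ on $X$, normalized as in \S\ref{subsec:harmonic}.

\begin{thmintro}\label{thm:A}
The map $\Phi\colon\Qcal\to\Ucal$ has the following properties.
\begin{itemize}
 \item[]\hspace{-0.7cm}\textbf{Existence:} for all very stable bundles $E$ on $X$ and $F$ on $\ov Y$, there are infinitely many $\rho\in\Mbold$ with $E_\rho\simeq E$ and $F_\rho\simeq F$.
 \item[]\hspace{-0.7cm}\textbf{Discreteness:} only finitely many of them have energy $e_X(\rho)$ below a given bound.
 \item[]\hspace{-0.7cm}\textbf{Completeness:} every piecewise real analytic path in $\Ucal$ lifts to a path in $\Qcal$, with any prescribed initial point.
 \item[]\hspace{-0.7cm}\textbf{Connectedness:} $\Qcal$ is connected and dense in $\Mbold$.
\end{itemize}
\end{thmintro}

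Thus the existence part of Bers' theorem survives for vector bundles, while uniqueness does not. The map $\Phi$ is transcendental and not proper, so that the difficulty is to prevent a solution $\rho$ from escaping to infinity when $(E,F)$ moves. We now describe how this is done, and then turn to applications.

\subsection{The action}
In Section \ref{sec:action} we define a function $V\colon\Qcal^{\st}\to\RBbb$, called the \emph{action}, from the energy of a Hermitian metric and its Donaldson functionals on $E_\rho$ and $F_\rho$. It plays the role that the Liouville action of Takhtajan--Teo \cite{TT} plays on quasi-Fuchsian space. Let $\omega_X$ be the K\"ahler form of the $L^2$ metric on $\Nbold(X)$, normalized as in \S\ref{subsec:moduli}.

\begin{thmintro}\label{thm:B}
\begin{enumerate}
 \item The action satisfies $i\partial\ov\partial V=\Phi^\ast(\omega_X+\omega_{\ov Y})$, and it is locally constant on the fibers of $\Phi$.
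 \item If $X=Y$ and $(g,r)\neq(2,2)$, the complex metric $\tau$ of \cite{EFW} has norm given by $\|\tau\|^2=e^{V/2\pi}$.
 \item If $\Phi(\rho)$ remains in a compact subset of $\Ucal$ and $e_X(\rho)\to\infty$, then
 \[
  V(\rho)=(1+o(1))\,\big(e_X(\rho)+e_Y(\rho)\big).
 \]
\end{enumerate}
\end{thmintro}

The third item is the central estimate of the article, and its proof occupies Sections \ref{sec:harmonic} and \ref{sec:coercive}. It says that the norm of the complex metric is proper relative to $\Ucal$. On the other hand, the differential of $V$ is the pairing of $d\Phi$ with two Higgs fields, and we show that these have size $O(\sqrt V)$. Hence $\sqrt V$ changes at a bounded rate when $(E,F)$ moves, and no solution can escape. Theorem \ref{thm:A} is deduced in Section \ref{sec:uniformization}.

\subsection{Applications}
Suppose that $X=Y$, and identify $\Nbold(\ov X)$ with the conjugate of $\Nbold(X)$. The Narasimhan--Seshadri correspondence is then a section of $\Phi$ over the diagonal, and it extends to a holomorphic section over a neighborhood of the diagonal. Theorem \ref{thm:A} describes the continuation of this germ.

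\begin{corintro}\label{cor:C}
The complexified Narasimhan--Seshadri correspondence continues along every piecewise real analytic path in $\Ucal$ issuing from the diagonal, with at most algebraic branch points. It has infinitely many branches over every point of $\Ucal$, and every $\rho\in\Qcal$ is a value of one of them.
\end{corintro}

Consequently, every holomorphic object on $\Mbold$ becomes a multivalued function on all of $\Ucal$. This applies to the complex metric, and to the Cappell--Miller torsion, which extends the Quillen metric \cite[Theorem G]{EFW}.

The branches can be counted and summed. Let $\Theta$ be the line bundle $IC_2$ of the universal bundle on $\Nbold(X)$. Over $\Qcal^{\st}$, the inverse $\tau^{-1}$ of the complex metric is a trivialization of $\Phi^\ast(\Theta\boxtimes\ov\Theta)$. We write $m(\rho)$ for the local degree of $\Phi$ at $\rho\in\Qcal$.

\begin{thmintro}\label{thm:D}
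\begin{enumerate}
 \item For arbitrary $X$ and $Y$, uniformly for $(E,F)$ in compact subsets of $\Ucal$,
 \[
  \sum_{\Phi(\rho)=(E,F),\ V(\rho)\leq T} m(\rho)=O(T^{d})\quad\text{as}\quad T\to\infty.
 \]
 \item If $X=Y$ and $(g,r)\neq(2,2)$, then for every integer $k\geq 1$ the series
 \[
  \sum_{\Phi(\rho)=(E,F)} m(\rho)\,\tau(\rho)^{-k}
 \]
 converges absolutely and locally uniformly to a holomorphic section of $(\Theta\boxtimes\ov\Theta)^k$ on $\Ucal$.
\end{enumerate}
\end{thmintro}

The series is a non-abelian counterpart of the Gaussian lattice sum which, by Poisson summation, gives the reproducing kernel of the theta functions on a Jacobian.

\subsection{Earlier work, and the scope of the results}
Near the unitary locus, $\Phi$ is a local isomorphism. For $X=Y$ this appears in the work of Kaledin--Verbitsky on non-Hermitian Yang--Mills connections \cite{KV}. Takhtajan \cite{Takhtajan} developed the analogy with Bers' theorem, and constructed local ``quasi-unitary'' sections in place of the global quasi-Fuchsian ones. Local expressions for the complex metric go back to Fay \cite{Fay}. To our knowledge, no global existence or discreteness statement was available.

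The closest global result is that of Baba \cite{Baba}, who proved that the holonomy varieties of projective structures on two distinct marked Riemann surfaces meet in a non-empty discrete set. His methods belong to the geometry of $\mathsf{PSL}_2(\CBbb)$ and differ from ours. Of the ingredients below, the use of eigenprojectors to compare two metrics goes back to Uhlenbeck--Yau \cite{UY} and Simpson \cite{Simpson:YM}. Lemma \ref{lemma:decoupling} is a weak form of the asymptotic decoupling of Mochizuki \cite{Mochizuki}. We include a proof, since we cannot impose any condition on the spectral curve.

Our results fall short of a complete picture in two respects. We do not prove existence or discreteness for the pairs of stable bundles in the proper closed subvariety complementary to $\Ucal$. Also, Theorem \ref{thm:D} gives an upper bound and not an asymptotic formula.

\subsection{Notation and conventions}
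The letter $Z$ stands for $X$ or $\ov Y$. The Hodge star of $Z$ is given by $\ast\, dz=-i\,dz$, and $\int_Z$ refers to the complex orientation. Thus $\ast_{\ov Y}=-\ast_Y$ and $\int_{\ov Y}=-\int_X$. Bundles have trivialized determinants, and Hermitian metrics have determinant one. For a $1$-form $c$ with values in endomorphisms we put $\|c\|^2=\int_Z\tr(c\wedge\ast c^\ast)$. Pointwise norms and unmarked integrals refer to a fixed conformal metric on the surface under discussion. The letter $C$ denotes a positive constant which may change from line to line, and which never depends on $\rho$.

\section{The action of a flat bundle}\label{sec:action}

In this section we define the action, compute its first two derivatives, and identify it with the norm of the complex metric.

\subsection{Metrics on flat bundles}
Let $(\Vcal,D)$ be a flat bundle on $\Sigma$. A Hermitian metric $h$ determines a decomposition $D=A+\Psi$, where $A$ is a unitary connection and $\Psi$ is a self-adjoint $1$-form. In a flat frame, $\Psi=-\frac12h^{-1}dh$. Flatness means that $d_A\Psi=0$ and $F_A+\Psi\wedge\Psi=0$. The energy of $h$ is
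\[
 \Ecal_Z(h)=\int_Z\tr(\Psi\wedge\ast\Psi).
\]
Notice that $\Ecal_{\ov Y}=\Ecal_Y$.

The Chern connection of $h$ on the holomorphic bundle $(\Vcal,D^{0,1})$ over $Z$ is $\nabla^h=D-2\Psi^{1,0}$. Its curvature is $F_h=-2D^{0,1}\Psi^{1,0}$. Since $\Psi^{1,0}=\frac12(\Psi+i\ast\Psi)$, this reads
\begin{equation}\label{eq:curvature}
 iF_h=d_A\ast\Psi-2i\,\Psi\wedge\Psi.
\end{equation}

Two metrics $h_0$ and $h_1$ are joined by the path $h_u=h_0e^{us}$, where $s$ is self-adjoint and trace-free. Along it we have $\dot\Psi=-\frac12(d_As-[\Psi,s])$, whence
\begin{equation}\label{eq:variation-metric}
 \frac{d}{du}\Ecal_Z(h_u)=\int_Z\tr(s\,d_A\ast\Psi),\qquad \frac{d}{du}\nabla^{h_u}=(\nabla^{h_u})^{1,0}s.
\end{equation}
Donaldson's functional is
\[
 M_Z(h_0,h_1)=\int_0^1\!\!\int_Z\tr(s\,iF_{h_u})\,du.
\]
It satisfies $M_Z(h_0,h_2)=M_Z(h_0,h_1)+M_Z(h_1,h_2)$, and $u\mapsto M_Z(h_0,h_u)$ is convex. See \cite{Donaldson:ASD} and \cite[Section 5]{Simpson:YM}.

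\subsection{Moduli spaces}\label{subsec:moduli}
Suppose that $E=(\Vcal,D^{0,1})$ is stable on $Z$. By Narasimhan--Seshadri, it has a unique metric $k_Z$ with flat Chern connection, and this metric depends smoothly on parameters. The difference
\[
 a_Z=D-\nabla^{k_Z}=2\Psi_{k_Z}^{1,0}
\]
is a trace-free holomorphic Higgs field on $E$. The correspondence $\rho\mapsto(E,a_Z)$ is a homeomorphism from the open set of $\Mbold$ where $E$ is stable onto the bundle of such Higgs fields over $\Nbold(Z)$. For fixed $E$ it is biholomorphic.

We abbreviate $M_Z(h)=M_Z(k_Z,h)$. If $h=k_Ze^s$, then convexity gives
\begin{equation}\label{eq:convexity}
 0\leq M_Z(h)\leq\int_Z\tr(s\,iF_h).
\end{equation}

A tangent vector $\dot E$ to $\Nbold(Z)$ has a harmonic representative $\mu$ of type $(0,1)$. We put $\|\dot E\|=\|\mu\|$ and $\langle a,\dot E\rangle=i\int_Z\tr(a\wedge\mu)$. The form $\omega_Z$ restricts to $i\|\partial_wE\|^2dw\wedge d\ov w$ on a holomorphic disc with coordinate $w$.

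The manifold $\Mbold$ is connected, and it is biholomorphic to the algebraic moduli space of irreducible connections on $Z$, see \cite{Simpson:moduli}. In the latter, stability and very stability of the underlying bundle are non-empty Zariski open conditions. Hence $\Qcal^{\st}$ and $\Qcal$ are complements of proper analytic subsets of $\Mbold$. In particular they are connected and dense, which is the last assertion of Theorem \ref{thm:A}.

\begin{lemma}\label{lemma:unitary}
The map $\Phi$ is a local isomorphism at every irreducible unitary representation.
\end{lemma}
\begin{proof}
A class in the kernel of $d\Phi$ has one representative which is holomorphic on $X$, and another which is antiholomorphic on $Y$. Because $\rho$ is unitary, the number $i\int_X\tr(\alpha\wedge\alpha^\ast)$ depends only on the class of a closed form $\alpha$. It is positive on non-zero forms of the first kind, and negative on non-zero forms of the second kind. So $d\Phi$ is injective, and we conclude by equality of dimensions.
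\end{proof}

\subsection{Definition and variation of the action}
Let $\rho\in\Qcal^{\st}$, and put $W_Z(h)=\Ecal_Z(h)-M_Z(h)$. By \eqref{eq:curvature} and \eqref{eq:variation-metric},
\begin{equation}\label{eq:beta}
 W_X(h_1)-W_X(h_0)=\beta(h_0,h_1):=2i\int_0^1\!\!\int_X\tr(s\,\Psi_u\wedge\Psi_u)\,du.
\end{equation}
The right hand side depends on $X$ only through its orientation. Therefore
\begin{equation}\label{eq:beta-bis}
 W_{\ov Y}(h_1)-W_{\ov Y}(h_0)=-\beta(h_0,h_1).
\end{equation}

\begin{definition}
The action of $\rho\in\Qcal^{\st}$ is
\[
 V(\rho)=\Ecal_X(h)+\Ecal_Y(h)-M_X(h)-M_{\ov Y}(h).
\]
By \eqref{eq:beta} and \eqref{eq:beta-bis}, it does not depend on the metric $h$.
\end{definition}

\begin{proposition}\label{prop:variation}
We have
\begin{equation}\label{eq:dV}
 dV=2\Real\big(\langle a_X,dE\rangle+\langle a_{\ov Y},dF\rangle\big),\qquad i\partial\ov\partial V=\Phi^\ast(\omega_X+\omega_{\ov Y}).
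\end{equation}
In particular, $V$ is locally constant on the fibers of $\Phi$.
\end{proposition}
\begin{proof}
Let $\alpha$ be a variation of $D$ through flat connections on a fixed smooth bundle, and keep the metrics fixed. Then $\delta\Psi=\frac12(\alpha+\alpha^\ast)$, so that
\[
 \delta\Ecal_Z(h)=2\Real\int_Z\tr(\alpha\wedge\ast\Psi).
\]
The Chern connection varies by $\alpha^{0,1}-(\alpha^{0,1})^\ast$. We integrate by parts and apply \eqref{eq:variation-metric}:
\[
 \int_Z\tr(s\,i\,\delta F_{h_u})=2\Real\Big(-i\int_Z\tr\big((\nabla^{h_u})^{1,0}s\wedge\alpha\big)\Big)=\frac{d}{du}\,4\Real\Big(i\int_Z\tr(\Psi_u^{1,0}\wedge\alpha)\Big).
\]
Now integrate from $k_Z$ to $h$. The variation of $k_Z$ itself does not contribute to $\delta M_Z(h)$, since $F_{k_Z}=0$. Using $\Psi^{1,0}=\frac12(\Psi+i\ast\Psi)$ at $h$, we find
\[
 \delta M_Z(h)=2\Real\Big(i\int_Z\tr(\Psi\wedge\alpha)\Big)+\delta\Ecal_Z(h)-2\Real\Big(i\int_Z\tr(a_Z\wedge\alpha)\Big).
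\]
The first terms for $X$ and for $\ov Y$ are opposite. This proves the formula for $dV$. It follows that $V$ is constant on the smooth part of each irreducible component of a fiber, and hence on each connected component.

Next let $D_w$ be a holomorphic family of flat connections, and $\alpha=\partial_wD_w$. Then
\[
 \partial_wV=\sum_Z i\int_Z\tr(a_Z\wedge\alpha),\qquad\partial_{\ov w}\alpha=0.
\]
Writing $\nabla=\nabla^{k_Z}$, we have
\[
 \partial_{\ov w}a_Z=-\partial_{\ov w}\nabla=(\alpha^{0,1})^\ast-\nabla^{1,0}(k_Z^{-1}\partial_{\ov w}k_Z).
\]
This $(1,0)$-form is $\nabla$-closed, because the connections $\nabla$ are flat. Hence it equals $\mu^\ast$, where $\mu$ is the harmonic part of $\alpha^{0,1}$. The contribution of $Z$ to $\partial_w\partial_{\ov w}V$ is thus $\|\mu\|^2$, as required.
\end{proof}

\subsection{Relationship to the complex metric}
Assume that $X=Y$ and $(g,r)\neq(2,2)$. We recall the following from \cite[Section 8]{EFW}. The flat metrics $k_X$ induce an intersection metric on $\Theta$. Its first Chern form is the fiber integral of the second Chern form of the universal bundle, which is $\omega_X/4\pi^2$ in our normalization. Where $E_\rho$ is stable, the line bundle $\Lcal_{\CS}(X)$ is the pullback of $\Theta^{-1}$, and so it inherits a metric. The same holds for $\ov X$. The complex metric $\tau$ is the holomorphic trivialization of $\Lcal_{\CS}(X)\otimes\Lcal_{\CS}(\ov X)$ on $\Mbold$ which is given by the Hermitian metric along the unitary locus.

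\begin{proposition}\label{prop:complex-metric}
On $\Qcal^{\st}$ we have $\log\|\tau\|^2=V/2\pi$.
\end{proposition}
\begin{proof}
Write the metric of $\Theta$ in a local frame as $e^{-\varphi(z,\ov z)}$. The function $\varphi$ is real analytic, and $i\partial\ov\partial\varphi=\omega_X/2\pi$. By Lemma \ref{lemma:unitary}, we can use $(z,\ov z')$ as coordinates on $\Mbold$ near a unitary point. In these coordinates
\[
 \log\|\tau\|^2=\varphi(z,\ov z)+\varphi(z',\ov z')-2\Real\varphi(z,\ov z'),
\]
which is the diastasis of Calabi \cite{Calabi}. It vanishes together with its differential along the unitary locus. So does $V$, by its definition and \eqref{eq:dV}. Moreover $\log\|\tau\|^2-V/2\pi$ is pluriharmonic on $\Qcal^{\st}$, again by \eqref{eq:dV}. Since the unitary locus is maximal totally real and $\Qcal^{\st}$ is connected, this difference is zero.
\end{proof}

Propositions \ref{prop:variation} and \ref{prop:complex-metric} establish the first two items of Theorem \ref{thm:B}.

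\section{Harmonic metrics of large energy}\label{sec:harmonic}

We will evaluate the action using the harmonic metrics of $\rho$ on $X$ and on $Y$. In this section we show that passing from one to the other has a negligible cost, and that their Chern curvatures are small. Stability plays no role here.

\subsection{Comparison of two metrics}\label{subsec:two-metrics}
Let $h_1=h_0e^s$ be two metrics on a flat bundle, with decompositions $D=A_0+\Psi_0=A_1+\Psi_1$. From $\Psi=-\frac12h^{-1}dh$ we obtain
\[
 -2\Psi_1=e^{-s}\big(d_{A_0}e^s-\Psi_0e^s-e^s\Psi_0\big).
\]
At a point of $\Sigma$, choose an $h_0$-unitary basis in which $s$ is diagonal, with entries $s_1\geq\ldots\geq s_r$. We put
\[
 y_{ij}=\tfrac12(s_i-s_j),\qquad P_{ij}=(\Psi_0)_{ij},\qquad Q_{ij}=(e^{s/2}\Psi_1e^{-s/2})_{ij}.
\]
Thus $Q$ is the matrix of $\Psi_1$ in an $h_1$-unitary basis. We often omit the indices, and quotients at $y=0$ are understood as limits. The previous identity becomes
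\[
 Q=\cosh(y)P-\frac{\sinh y}{2y}(d_{A_0}s)_{ij}.
\]
For a smooth function $p\colon\RBbb\to\RBbb$, it follows that
\begin{equation}\label{eq:dp}
 \big(d_{A_0}p(s)\big)_{ij}=\frac{p(s_i)-p(s_j)}{\sinh y}\big(\cosh(y)P-Q\big).
\end{equation}
Replacing $s$ by $us$, we also obtain
\begin{equation}\label{eq:Jacobi}
 (e^{us/2}\Psi_ue^{-us/2})_{ij}=\frac{\sinh((1-u)y)P+\sinh(uy)Q}{\sinh y}.
\end{equation}
On the eigenspaces of $s$, the diagonal blocks of $d_{A_0}s$ are those of $2(P-Q)$. By first order perturbation theory, the Lipschitz functions $s_i$ therefore satisfy
\begin{equation}\label{eq:Lipschitz}
 |ds_i|\leq 2\big(|\Psi_0|_{h_0}+|\Psi_1|_{h_1}\big)\quad\text{almost everywhere.}
\end{equation}

The integrand of $\beta$ is quadratic in $\Psi$. The next proposition shows that $\beta$ nevertheless obeys a linear bound.

\begin{proposition}\label{prop:beta}
With $\ast=\ast_X$ and a constant depending only on $r$, we have
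\[
 |\beta(h_0,h_1)|\leq C\big(\|d_{A_0}\ast\Psi_0\|_{L^1}+\|d_{A_1}\ast\Psi_1\|_{L^1}\big),
\]
where the norms are taken with respect to $h_0$ and $h_1$, respectively.
\end{proposition}
\begin{proof}
If $\psi_{ij}$ denotes the entry \eqref{eq:Jacobi}, then $\tr(s\,\Psi_u\wedge\Psi_u)=\sum y_{ij}\,\psi_{ij}\wedge\ov{\psi}_{ij}$. Because $\sinh(uy)/\sinh y\leq e^{-(1-u)|y|}$, integration in $u$ gives
\begin{equation}\label{eq:beta-bound}
 |\beta(h_0,h_1)|\leq C\int\sum_{i,j}\min(|y|,1)\big(|P|^2+|Q|^2\big).
\end{equation}

Let $p$ be non-decreasing, with $|p|\leq 1$. By Stokes' theorem and \eqref{eq:dp},
\[
 -\int_X\tr\big(p(s)\,d_{A_0}\ast\Psi_0\big)=\int\sum_{i,j}\frac{p(s_i)-p(s_j)}{\sinh y}\big(\cosh(y)|P|^2-\Real\langle P,Q\rangle\big).
\]
Exchanging the metrics replaces $s$ by $-s$, and exchanges $P$ and $Q$. Hence
\[
 \int_X\tr\big(p(s)\,d_{A_1}\ast\Psi_1\big)=\int\sum_{i,j}\frac{p(s_i)-p(s_j)}{\sinh y}\big(\cosh(y)|Q|^2-\Real\langle P,Q\rangle\big).
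\]
We add these identities. Since $2\Real\langle P,Q\rangle\leq|P|^2+|Q|^2$, we find
\begin{equation}\label{eq:convex-bound}
 \int\sum_{i,j}|p(s_i)-p(s_j)|\tanh\Big(\frac{|y|}{2}\Big)\big(|P|^2+|Q|^2\big)\leq C\sum_{\nu=0,1}\|d_{A_\nu}\ast\Psi_\nu\|_{L^1}.
\end{equation}

We apply \eqref{eq:convex-bound} to the flat bundle $\End\Vcal$ with its two induced metrics, and to $p(x)=\tanh(x/\delta)$. The elementary matrix $\epsilon_{ij}$ is an eigenvector of $\operatorname{ad}s$ with eigenvalue $2y_{ij}$. For $i\neq j$, the coefficient of $\epsilon_{ij}$ in $[P,\epsilon_{jj}]$ is $P_{ij}$, and similarly for $Q$. Keeping only these terms, we see that the right hand side of \eqref{eq:convex-bound}, with a larger constant, bounds
\[
 \int\sum_{i\neq j}\tanh\Big(\frac{2|y|}{\delta}\Big)\tanh\Big(\frac{|y|}{2}\Big)\big(|P|^2+|Q|^2\big).
\]
Let $\delta\to0$ and compare with \eqref{eq:beta-bound}. This concludes the proof.
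\end{proof}

\subsection{Harmonic metrics}\label{subsec:harmonic}
By Corlette and Donaldson \cite{Corlette,Donaldson:harmonic}, every $\rho\in\Mbold$ has a unique metric $h_Z$ with $d_A\ast_Z\Psi=0$. It minimizes $\Ecal_Z$, and we put $e_Z(\rho)=\Ecal_Z(h_Z)$. The energies $e_X$ and $e_Y=e_{\ov Y}$ are bounded by constant multiples of each other. From now on we write
\[
 t=t(\rho)=1+\sqrt{e_X(\rho)+e_Y(\rho)}.
\]

For $h_Z$, the Bochner formula of Eells--Sampson \cite{ES} gives
\[
 C\Delta|\Psi|^2\geq|\nabla_A\Psi|^2+|\Psi\wedge\Psi|^2-C^2|\Psi|^2.
\]
By integration and the mean value inequality,
\begin{equation}\label{eq:Bochner}
 \sup|\Psi|+\|\nabla_A\Psi\|_{L^2}+\|\Psi\wedge\Psi\|_{L^2}\leq Ct.
\end{equation}
For either choice of $Z$ we have $|d_A\ast_X\Psi|\leq C(|\nabla_A\Psi|+|\Psi|)$. Proposition \ref{prop:beta} thus has the following consequence.

\begin{corollary}\label{cor:beta}
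For all $\rho\in\Mbold$, we have $|\beta(h_X,h_{\ov Y})|\leq Ct$.\qed
\end{corollary}

By \eqref{eq:curvature}, the Chern curvature of $h_Z$ on $Z$ is $-2\Psi\wedge\Psi$. We need to improve slightly on the bound for it given by \eqref{eq:Bochner}.

\begin{lemma}\label{lemma:decoupling}
For the harmonic metric $h_Z$, we have $\|\Psi\wedge\Psi\|_{L^1}=o(t)$ as $t\to\infty$.
\end{lemma}
\begin{proof}
It is enough to show that every sequence with $t_n\to\infty$ has a subsequence along which the estimate holds. The forms $\theta_n=\Psi_n^{1,0}$ are holomorphic for $A_n^{0,1}$. By \eqref{eq:Bochner}, the $\theta_n/t_n$ are uniformly bounded, so we may assume that their characteristic polynomials converge. Outside a finite set $S\subset Z$, the limit has a constant number of distinct roots.

Let $U$ be a small coordinate disc whose closure avoids $S$. Denote these roots on $U$ by $\lambda_i\,dz$, and write $\theta_n=t_n\phi_n\,dz$. For large $n$, let $\Pi_{i,n}$ be the spectral projector of $\phi_n$ attached to the eigenvalues near $\lambda_i$, and put
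\[
 \nu_n=\phi_n-\sum_i\lambda_i\Pi_{i,n}.
\]
These endomorphisms are holomorphic, commute with $\phi_n$, and are uniformly bounded by the Cauchy formula for the projectors.

By \eqref{eq:Bochner}, $[\phi_n,\phi_n^\ast]\to0$ in $L^2(U)$, and we may assume that the convergence holds almost everywhere. At a point where it does, every limit of the matrices of $\phi_n$ in unitary bases is normal, with eigenvalues $\lambda_i$. Therefore $|\nu_n|^2\to0$, and $|\Pi_{i,n}|^2$ tends to the multiplicity of $\lambda_i$. By dominated convergence, these limits hold in $L^1(U)$.

Let $f_n$ be one of $\nu_n$ and $\Pi_{i,n}$. The equation $F_A+\Psi\wedge\Psi=0$ reads $[\nabla_{\ov z},\nabla_z]=t_n^2[\phi_n,\phi_n^\ast]$. Because $f_n$ is holomorphic and commutes with $\phi_n$, it follows that
\[
 \partial_z\partial_{\ov z}|f_n|^2=|\nabla_zf_n|^2+t_n^2\,\big|[\phi_n^\ast,f_n]\big|^2.
\]
The left hand side tends to zero as a distribution, since $|f_n|^2$ tends to a constant. Thus $t_n[\phi_n^\ast,f_n]\to0$ in $L^2_{\mathrm{loc}}(U)$. By the definition of $\nu_n$, the same holds for $t_n[\phi_n^\ast,\phi_n]$.

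We have shown that $t_n^{-1}\Psi_n\wedge\Psi_n\to0$ in $L^2_{\mathrm{loc}}(Z\setminus S)$. This sequence is bounded in $L^2(Z)$, so it tends to zero in $L^1(Z)$ by the Cauchy--Schwarz inequality.
\end{proof}

\section{Growth of the action}\label{sec:coercive}

In this section we compare the harmonic metric with the Narasimhan--Seshadri metric, and we complete the proof of Theorem \ref{thm:B}. This is where very stability enters.

\subsection{Comparison with the Narasimhan--Seshadri metric}
Let $K\subset\Nbold^{\vs}(Z)$ be compact. Equip $E\in K$ with the metric $k=k_Z$ and its flat Chern connection $\nabla$. For holomorphic Higgs fields $a$ and smooth trace-free endomorphisms $f$, we have, uniformly on $K$,
\begin{equation}\label{eq:uniform}
 \sup|a|\leq C\|a\|,\qquad\|a\|^2\leq C\int\dist(a,\mathrm{Nil})^2,\qquad\|f\|_{L^2}\leq C\|\nabla f\|.
\end{equation}
Here $\dist(a,\mathrm{Nil})$ is the pointwise distance to the cone of nilpotent elements. The first two inequalities follow from homogeneity and the compactness of the set of Higgs fields of norm one over $K$. For the second one, we use that none of these is nilpotent. The third inequality holds because $\nabla$ is irreducible.

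\begin{proposition}\label{prop:comparison}
For $\rho\in\Mbold$ whose underlying bundle on $Z$ lies in $K$, we have
\[
 \|a_Z\|\leq Ct,\qquad 0\leq M_Z(h_Z)\leq Ct^2.
\]
Moreover, $M_Z(h_Z)=o(t^2)$ as $t\to\infty$, uniformly on $K$.
\end{proposition}
\begin{proof}
Write $a=a_Z$, $h=h_Z=ke^s$ and $\Lambda=t+\|a\|$. We use the notation of \S\ref{subsec:two-metrics} with $h_0=k$ and $h_1=h$. Since $\Psi_0=\frac12(a+a^\ast)$, the bounds \eqref{eq:Bochner} and \eqref{eq:uniform} give
\[
 |P|\leq C\Lambda,\qquad|Q|\leq Ct.
\]
The proof has three steps.

\medskip
\noindent\emph{Step 1: $\sup|s|\leq C\Lambda$.} Fix $1\leq l<r$, and let $L$ be the minimum of $s_l-s_{l+1}$ on $\Sigma$. By \eqref{eq:Lipschitz} and $\tr s=0$, it suffices to prove that $L\leq C\Lambda$. We may assume that $L\geq1$.

The orthogonal projector $\Pi$ on the first $l$ eigenvectors of $s$ is then smooth. Locally it has the form $p(s)$, so that \eqref{eq:dp} applies. Consider the two non-zero blocks of $D\Pi=d_{A_0}\Pi+[\Psi_0,\Pi]$:
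\[
 B=\Pi(D\Pi)(1-\Pi),\qquad B'=(1-\Pi)(D\Pi)\Pi.
\]
For $i\leq l<j$ we have $y_{ij}\geq L/2$ and
\[
 B_{ij}=(\coth y-1)P-\frac{Q}{\sinh y}.
\]
Therefore $|B|\leq C\Lambda e^{-L/2}$. The same computation gives $|B'|\leq C\Lambda$. Up to sign, the connection induced by $D$ on the smooth subbundle $W=\ker\Pi$ has curvature $B'\wedge B$. We infer that
\[
 |\deg W|\leq C\Lambda^2e^{-L/2}.
\]

We compute this degree again with the flat unitary connection $\nabla$. If $G=\Pi(\nabla\Pi)(1-\Pi)$, the Chern--Weil formula gives
\[
 2\pi\deg W=\|G^{0,1}\|^2-\|G^{1,0}\|^2.
\]
But $G^{0,1}=B^{0,1}$, because $\nabla^{0,1}=D^{0,1}$. Hence
\[
 \|\nabla\Pi\|^2=2\|G\|^2\leq C\Lambda^2e^{-L/2}.
\]
The left hand side is bounded below by a positive constant, by \eqref{eq:uniform} applied to $f=\Pi-\frac lr\mathrm{id}$. So $e^{L/2}\leq C\Lambda^2$, which is more than we need.

\medskip
\noindent\emph{Step 2: $\|a\|\leq Ct$.} Put $I=\int_Z\tr(s\,iF_h)$. Since $F_h=-2\Psi_1\wedge\Psi_1$, the first step and \eqref{eq:Bochner} yield
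\begin{equation}\label{eq:I}
 I\leq C\Lambda\,\|\Psi_1\wedge\Psi_1\|_{L^1}\leq C\Lambda t.
\end{equation}
The difference between the two Chern connections is
\[
 c=\nabla^h-\nabla=a-2\Psi_1^{1,0}=e^{-s}\nabla^{1,0}e^s,
\]
and $F_h=\nabla^{0,1}c$. In the $k$-unitary eigenbasis of $s$, we have $c_{ij}=\frac{1-e^{-2y}}{2y}(\nabla^{1,0}s)_{ij}$. Integration by parts thus gives
\[
 I=i\int_Z\tr\big(c\wedge(\nabla^{1,0}s)^\ast\big)=\int\sum_{i,j}\frac{2y}{1-e^{-2y}}\,|c_{ij}|^2\geq\int\sum_{i\leq j}|c_{ij}|^2.
\]

For $i\leq j$ we have $y_{ij}\geq0$ and $a_{ij}=c_{ij}+2e^{-y}Q_{ij}^{1,0}$, so that $|a_{ij}|\leq|c_{ij}|+Ct$. The remaining entries of $a$ form a strictly triangular matrix, which is nilpotent. By \eqref{eq:uniform} and \eqref{eq:I},
\[
 \|a\|^2\leq C\int\sum_{i\leq j}|a_{ij}|^2\leq C(I+t^2)\leq C\big(t\|a\|+t^2\big).
\]
This implies $\|a\|\leq Ct$.

\medskip
\noindent\emph{Step 3: conclusion.} We now know that $\Lambda\leq Ct$. By \eqref{eq:convexity} and \eqref{eq:I},
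\[
 0\leq M_Z(h)\leq I\leq Ct\,\|\Psi_1\wedge\Psi_1\|_{L^1}.
\]
The remaining assertions follow from \eqref{eq:Bochner} and Lemma \ref{lemma:decoupling}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
Only the third item remains to be proven. We evaluate the action at $h_X$, and use \eqref{eq:beta-bis} to replace $h_X$ by $h_{\ov Y}$ in $W_{\ov Y}$. The result is the exact formula
\begin{equation}\label{eq:main}
 V=e_X+e_Y-M_X(h_X)-M_{\ov Y}(h_{\ov Y})+\beta(h_X,h_{\ov Y}).
\end{equation}
Over a compact subset of $\Ucal$, the Donaldson functionals are $o(t^2)$ by Proposition \ref{prop:comparison}. The last term is $O(t)$ by Corollary \ref{cor:beta}. \qed

\medskip
We record the estimate in the form in which it will be used.

\begin{corollary}\label{cor:proper}
Let $K\subset\Ucal$ be compact. There is a constant $C_0$ such that $V+C_0\geq1$ on $\Phi^{-1}(K)$, and the function $R=\sqrt{V+C_0}$ has the following properties there.
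\begin{enumerate}
 \item We have $C^{-1}t\leq R\leq Ct$ and $\|a_X\|+\|a_{\ov Y}\|\leq CR$.
 \item For every tangent vector $v$ to $\Mbold$, we have $|dR(v)|\leq C\|d\Phi(v)\|$.
 \item For every $T$, the set $\Phi^{-1}(K)\cap\{R\leq T\}$ is compact.
\end{enumerate}
\end{corollary}
\begin{proof}
By \eqref{eq:main}, we have $|V|\leq Ct^2$ on $\Phi^{-1}(K)$, and $V/t^2\to1$ as $t\to\infty$. This gives $C_0$ and, with Proposition \ref{prop:comparison}, the first item. The second one then follows from \eqref{eq:dV}.

Consider a sequence in the set of the third item. The Higgs fields $a_X$ and $a_{\ov Y}$ are bounded, so we may assume that $(E,a_X)$ and $(F,a_{\ov Y})$ converge. By \S\ref{subsec:moduli}, each of these limits determines a limit of the sequence in $\Mbold$. The two points coincide since $\Mbold$ is Hausdorff. Hence the limit lies in $\Phi^{-1}(K)$, and $R\leq T$ there by continuity.
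\end{proof}

\section{Simultaneous uniformization}\label{sec:uniformization}

We now prove Theorem \ref{thm:A}. Discreteness and completeness follow from Corollary \ref{cor:proper}. They allow us to transport to every fiber of $\Phi$ some explicit solutions, which we construct from line bundles on a covering of $\Sigma$.

\subsection{Discreteness}
\begin{proposition}\label{prop:discrete}
A fiber of $\Phi\colon\Qcal\to\Ucal$ has only finitely many points of bounded energy.
\end{proposition}
\begin{proof}
The action is constant on each connected component of the fiber over $(E,F)$, by Proposition \ref{prop:variation}. Hence the component is compact, by Corollary \ref{cor:proper}. It is also an analytic subset of the affine space of holomorphic connections on $E$, so it is a point. Thus the fiber is discrete, and we conclude by items (1) and (3) of the same corollary.
\end{proof}

A holomorphic map with discrete fibers between manifolds of the same dimension is, near each point, a finite branched covering. So the local degree $m(\rho)\geq1$ is defined for all $\rho\in\Qcal$.

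\subsection{Completeness}
Let $K\subset\Ucal$ be compact, and let $R$ be as in Corollary \ref{cor:proper}. For $x\in K$ we put
\[
 n(x,T)=\sum_{\Phi(\rho)=x,\ R(\rho)\leq T}m(\rho).
\]

\begin{proposition}\label{prop:lifting}
Let $\gamma\colon[0,1]\to K$ be a piecewise real analytic path of speed at most $\ell$. Then $\gamma$ lifts to $\Qcal$, with any prescribed initial point. Furthermore, there is a constant $C$ depending only on $K$ such that, for all $T$,
\begin{equation}\label{eq:monotone}
 n(\gamma(1),T+C\ell)\geq n(\gamma(0),T).
\end{equation}
\end{proposition}
\begin{proof}
We begin with a local statement. Let $\rho$ lie over $\gamma(u_0)$, and let $O$ be a small neighborhood of $\rho$ on which $\Phi$ is a branched covering of degree $m(\rho)$. On either side of $u_0$, the path extends to a holomorphic map from a disc. The fiber product of this disc with $O$ is a complex curve, finite over the disc. Its normalization shows that, for $u$ near $u_0$, the points $\rho'$ of $O$ over $\gamma(u)$ lie on finitely many lifts of $\gamma$ which start at $\rho$ and are smooth for $u\neq u_0$. We integrate item (2) of Corollary \ref{cor:proper} along these lifts:
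\begin{equation}\label{eq:local-Lipschitz}
 |R(\rho')-R(\rho)|\leq C\ell\,|u-u_0|.
\end{equation}

In particular lifts exist locally, and $R$ is Lipschitz along every continuous lift. A lift defined on an interval $[0,u_1)$ therefore remains in a compact set. Its limit set at $u_1$ is connected and contained in a discrete fiber, so the lift extends to $u_1$. Hence a maximal lift is defined on $[0,1]$.

For the second assertion, put $\nu(u)=n(\gamma(u),T+C\ell u)$ and fix $u_0$. For $u>u_0$ close to $u_0$, each point $\rho$ counted by $\nu(u_0)$ gives rise to nearby points of total multiplicity $m(\rho)$. These are counted by $\nu(u)$, because of \eqref{eq:local-Lipschitz}. So $\nu(u)\geq\nu(u_0)$. For $u<u_0$ close to $u_0$, compactness shows that the points counted by $\nu(u)$ are close to points counted by $\nu(u_0)$. So $\nu(u)\leq\nu(u_0)$. Thus $\nu$ is non-decreasing, which proves \eqref{eq:monotone}.
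\end{proof}

\subsection{Existence}
\begin{lemma}\label{lemma:induced}
There is a point of $\Nbold(X)\times\Nbold(\ov Y)$ with infinitely many preimages at which $\Phi$ is a local isomorphism.
\end{lemma}
\begin{proof}
Let $q\colon\widetilde\Sigma\to\Sigma$ be a connected unramified cyclic covering of degree $r$, with deck group generated by $\sigma$. We lift $X$ and $Y$ to $\widetilde\Sigma$. Choose a unitary local system $\chi_0$ of rank one on $\widetilde\Sigma$ with $\det q_\ast\chi_0$ trivial, for instance the pullback of an $r$-th root of $(\det q_\ast\CBbb)^{-1}$. Let
\[
 H=\ker\big(q_\ast\colon H^1(\widetilde\Sigma,\CBbb)\to H^1(\Sigma,\CBbb)\big),\qquad H_\ZBbb=H\cap H^1(\widetilde\Sigma,2\pi i\ZBbb).
\]
The space $H$ has dimension $b=(r-1)(2g-2)>0$, and $H_\ZBbb$ has rank $b$. For $\eta\in H$, the local system $\rho_\eta=q_\ast(\chi_0e^\eta)$ has rank $r$ and trivial determinant.

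The space $H$ is a sub-Hodge structure for both $X$ and $Y$. By the argument of Lemma \ref{lemma:unitary}, the linear map
\[
 \iota\colon H\longrightarrow H^{0,1}_X\oplus H^{0,1}_{\ov Y},\qquad\eta\longmapsto(\eta^{0,1}_X,\eta^{0,1}_{\ov Y})
\]
is an isomorphism. The group $H_\ZBbb$ projects to a lattice in each summand. Let $\Gamma\subset H$ be the preimage of the product of these two lattices. It has rank $2b$. The two holomorphic line bundles induced by $\chi_0e^\eta$ depend only on $\eta$ modulo $\Gamma$, and hence so does the pair $(E_{\rho_\eta},F_{\rho_\eta})$.

On the other hand, $\chi_0e^\eta$ determines $\eta$ modulo $H_\ZBbb$, and $\rho_\eta$ determines $\chi_0e^\eta$ up to at most $r$ choices. Since $\Gamma/H_\ZBbb$ is infinite, every coset of $\Gamma$ produces infinitely many representations inducing the same pair.

It remains to choose the coset. If $L$ is a line bundle of degree zero on the covering, then $q_\ast L$ is stable exactly when $(\sigma^j)^\ast L\not\simeq L$ for $0<j<r$. Indeed, $L$ has a flat unitary structure, and this is the condition for the induced unitary representation to be irreducible. Because $\sigma^j\neq1$ on $H$, the set of $\eta$ with $\rho_\eta\in\Qcal^{\st}$ is the complement of a proper analytic subset of $H$. It is therefore connected, and it contains purely imaginary classes. For those, $\rho_\eta$ is unitary, and the Jacobian of $\Phi$ does not vanish at $\rho_\eta$ by Lemma \ref{lemma:unitary}.

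Thus the set $H^\circ$ of those $\eta$ for which $\Phi$ is defined and locally invertible at $\rho_\eta$ is open and dense in $H$. By Baire's theorem, $H^\circ$ contains a coset of $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Connectedness was established in \S\ref{subsec:moduli}, discreteness in Proposition \ref{prop:discrete}, and completeness in Proposition \ref{prop:lifting}.

For existence, let $x\in\Ucal$ and $N\geq1$. Every point sufficiently close to the one provided by Lemma \ref{lemma:induced} has at least $N$ preimages. Since $\Ucal$ is dense, there is such a point $x'$ in $\Ucal$. Since $\Ucal$ is connected, we can join $x'$ to $x$ by a piecewise real analytic path in $\Ucal$. By \eqref{eq:monotone}, the total multiplicity of the fiber over $x$ is at least $N$. As $N$ is arbitrary and each $m(\rho)$ is finite, this fiber is infinite.
\end{proof}

\section{Applications to the complex metric}\label{sec:applications}

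We conclude with the proofs of Corollary \ref{cor:C} and Theorem \ref{thm:D}.

\subsection{Analytic continuation}
\begin{proof}[Proof of Corollary \ref{cor:C}]
By Lemma \ref{lemma:unitary}, the complexified correspondence is the local inverse of $\Phi$ at the unitary representations. A continuation along a path in $\Ucal$ amounts to a lift of this path to $\Qcal$, and lifts exist by Theorem \ref{thm:A}. The singularities encountered are algebraic branch points, because $\Phi$ is locally a finite branched covering. Finally, any $\rho\in\Qcal$ can be joined to a unitary point by a piecewise real analytic path in the connected manifold $\Qcal$, and this path is a lift of its image.
\end{proof}

\subsection{Counting the branches}
\begin{proof}[Proof of Theorem \ref{thm:D} (1)]
Fix $(E,F)\in\Ucal$, and small coordinate balls $U'\ni E$ and $U\ni F$ such that $K=\ov{U'}\times\ov U\subset\Ucal$. By \eqref{eq:monotone},
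\begin{equation}\label{eq:compare-counts}
 n(x,T)\leq n(x',T+C)\qquad\text{for all }x,x'\in K.
\end{equation}
Since $R^2=V+C_0$, we have to show that $n(x,T)=O(T^{2d})$ on $K$.

We identify the space of holomorphic connections on $E$ with $\CBbb^d$, by means of $a=a_X$. Let $\Omega\subset\CBbb^d$ be the set where the bundle induced on $\ov Y$ is stable, and $f\colon\Omega\to\Nbold(\ov Y)$ the resulting map. The complement of $\Omega$ is an analytic subset, and it is proper by Theorem \ref{thm:A}.

On $\Omega$ we have $i\partial\ov\partial V=f^\ast\omega_{\ov Y}\geq0$. Evaluating the action at $k_X$ and using \eqref{eq:convexity}, we also have
\[
 V\leq\Ecal_X(k_X)+\Ecal_Y(k_X)\leq C\|a\|^2.
\]
Hence $\psi=\max(V+C_0,0)$ extends to a plurisubharmonic function on $\CBbb^d$, with $0\leq\psi\leq C(1+\|a\|^2)$. The Chern--Levine--Nirenberg inequality \cite[Chapter III, \S3]{Demailly} bounds the Monge--Amp\`ere mass of a plurisubharmonic function on the unit ball by a constant times the $d$-th power of its supremum norm on the ball of radius two. Applied to $a\mapsto T^{-2}\psi(Ta)$, it gives
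\[
 \int_{\|a\|\leq T}(i\partial\ov\partial\psi)^d\leq CT^{2d}\qquad\text{for }T\geq1.
\]

On the open set $f^{-1}(U)$ we have $\psi=V+C_0$, and $\|a\|\leq CR$ by Corollary \ref{cor:proper}. The area formula thus yields
\[
 \int_{F'\in U}n\big((E,F'),T\big)\,\omega_{\ov Y}^d=\int_{f^{-1}(U)\cap\{R\leq T\}}(i\partial\ov\partial\psi)^d\leq CT^{2d}.
\]
Together with \eqref{eq:compare-counts}, this proves the claim.
\end{proof}

\subsection{The sum over the branches}
\begin{proof}[Proof of Theorem \ref{thm:D} (2)]
We work over the interior of a compact set $K\subset\Ucal$. By Proposition \ref{prop:complex-metric},
\[
 \|\tau^{-k}\|=e^{-k(R^2-C_0)/4\pi}.
\]
The first part of the theorem shows that the series converges absolutely and uniformly on $K$.

Let $\chi\colon\RBbb\to[0,1]$ be a smooth function, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. By Corollary \ref{cor:proper}, the map $\Phi$ is proper on the support of $\chi(R-T)$. We can thus form the direct image
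\[
 S_T=\Phi_\ast\big(\chi(R-T)\,\tau^{-k}\big).
\]
This is a continuous section, given by a finite sum over each fiber with the weights $m(\rho)$. As $T\to\infty$, it converges uniformly to the series.

The direct image commutes with $\ov\partial$ in the sense of currents, so that
\[
 \ov\partial S_T=\Phi_\ast\big(\chi'(R-T)\,\tau^{-k}\,\ov\partial R\big).
\]
Almost everywhere, this is a sum over the local inverses of $\Phi$. On each of them $\ov\partial R$ is uniformly bounded, by item (2) of Corollary \ref{cor:proper}. Therefore
\[
 \|\ov\partial S_T\|_{L^\infty}\leq CT^{2d}e^{-kT^2/4\pi}\longrightarrow0.
\]
The limit of the $S_T$ is continuous and $\ov\partial$-closed, hence holomorphic.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Baba} S.~Baba, \emph{Bers' simultaneous uniformization and the intersection of Poincar\'e holonomy varieties}, Geom. Funct. Anal. \textbf{33} (2023).

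\bibitem{Bers} L.~Bers, \emph{Simultaneous uniformization}, Bull. Amer. Math. Soc. \textbf{66} (1960), 94--97.

\bibitem{Calabi} E.~Calabi, \emph{Isometric imbedding of complex manifolds}, Ann. of Math. \textbf{58} (1953), 1--23.

\bibitem{Corlette} K.~Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. \textbf{28} (1988), 361--382.

\bibitem{Demailly} J.-P.~Demailly, \emph{Complex analytic and differential geometry}, open content book, Institut Fourier, 2012.

\bibitem{Donaldson:ASD} S.~K.~Donaldson, \emph{Anti self-dual Yang--Mills connections over complex algebraic surfaces and stable vector bundles}, Proc. London Math. Soc. \textbf{50} (1985), 1--26.

\bibitem{Donaldson:harmonic} S.~K.~Donaldson, \emph{Twisted harmonic maps and the self-duality equations}, Proc. London Math. Soc. \textbf{55} (1987), 127--131.

\bibitem{ES} J.~Eells and J.~H.~Sampson, \emph{Harmonic mappings of Riemannian manifolds}, Amer. J. Math. \textbf{86} (1964), 109--160.

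\bibitem{EFW} D.~Eriksson, G.~Freixas i Montplet and R.~A.~Wentworth, \emph{Complex Chern--Simons bundles in the relative setting}, arXiv:2109.02033.

\bibitem{Fay} J.~Fay, \emph{Kernel functions, analytic torsion, and moduli spaces}, Mem. Amer. Math. Soc. \textbf{96} (1992), no.~464.

\bibitem{KV} D.~Kaledin and M.~Verbitsky, \emph{Non-Hermitian Yang--Mills connections}, Selecta Math. \textbf{4} (1998), 279--320.

\bibitem{Laumon} G.~Laumon, \emph{Un analogue global du c\^one nilpotent}, Duke Math. J. \textbf{57} (1988), 647--671.

\bibitem{Mochizuki} T.~Mochizuki, \emph{Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces}, J. Topol. \textbf{9} (2016), 1021--1073.

\bibitem{NS} M.~S.~Narasimhan and C.~S.~Seshadri, \emph{Stable and unitary vector bundles on a compact Riemann surface}, Ann. of Math. \textbf{82} (1965), 540--567.

\bibitem{Simpson:YM} C.~T.~Simpson, \emph{Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc. \textbf{1} (1988), 867--918.

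\bibitem{Simpson:moduli} C.~T.~Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety II}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{80} (1994), 5--79.

\bibitem{Takhtajan} L.~A.~Takhtajan, \emph{Goldman form, flat connections and stable vector bundles}, arXiv:2105.03745.

\bibitem{TT} L.~A.~Takhtajan and L.-P.~Teo, \emph{Liouville action and Weil--Petersson metric on deformation spaces, global Kleinian reciprocity and holography}, Comm. Math. Phys. \textbf{239} (2003), 183--240.

\bibitem{UY} K.~Uhlenbeck and S.-T.~Yau, \emph{On the existence of Hermitian--Yang--Mills connections in stable vector bundles}, Comm. Pure Appl. Math. \textbf{39} (1986), S257--S293.

\end{thebibliography}

\end{document}
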